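\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathcal Z}
\newcommand{\tA}{\widetilde A}
\newcommand{\tB}{\widetilde B}
\newcommand{\Bo}{\mathcal B}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Peak projections and factor states]{Peak projections and the failure
of the factorial Stone--Weierstrass and extension conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Longo and Popa proved in 1984 that no proper unital $C^*$-subalgebra of a
separable $C^*$-algebra separates its factor states, and that a factor state
of a separable $C^*$-subalgebra always extends to a factor state. We show
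that both statements are false for general $C^*$-algebras. First we construct
a proper inclusion $B\subset A$ of simple, unital, nuclear $C^*$-algebras,
each with a unique trace, such that $B$ is weakly dense in $A$ in every direct
sum of factor representations. The method is to resolve a continuum of peak
projections, placing a rescaled copy of the whole inclusion at each of them.
We then construct a group $\Gamma$ and a compact $\Gamma$-space $Y$ such that
the canonical trace of $C^*_r(\Gamma)$ is a factor state with no factorial
extension to $C(Y)\rtimes_r\Gamma$. No axioms beyond ZFC are used.
\end{abstract}

\maketitle

\section{Introduction}

By the Stone--Weierstrass theorem, a unital $C^*$-subalgebra of $C(K)$ which
separates the points of the compact space $K$ is all of $C(K)$. For a
subalgebra which is not selfadjoint, information about individual points is
much less decisive. Cole \cite{Cole} found a proper uniform algebra for which
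every point is a peak point.

Now let $B\subset A$ be a unital inclusion of $C^*$-algebras. There are two
natural substitutes for the points of $K$: the pure states of $A$, and the
larger class of \emph{factor states}, whose GNS representations generate
factors. Kaplansky \cite{Kap} proved that $B=A$ if $A$ is of type I and $B$
separates the pure states. Sakai \cite{Sak} obtained the same conclusion when
$A$ is separable and $B$ is nuclear. Glimm \cite{Gl} obtained it for arbitrary
$A$ when $B$ separates the weak* closure of the pure states. Akemann
\cite{Ak} introduced open and closed projections as a tool for this problem.
Hay \cite{Hay} carried them over to nonselfadjoint algebras and defined peak
projections, and the main question left in his paper was settled by the work
of Read \cite{Read}.

The \emph{factorial Stone--Weierstrass conjecture} asserts that $B=A$ whenever
$B$ separates the factor states of $A$. Its companion, the \emph{factorial
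extension conjecture}, asserts that every factor state of $B$ extends to a
factor state of $A$. Following work of Anderson and Bunce \cite{AnB}, both
were proved in the separable case by Longo \cite{Lo} and Popa \cite{Po}; see
also \cite{ArB}. We know of no earlier counterexample to either of them.

In this paper we disprove both conjectures. Theorem \ref{main} gives a proper
inclusion $B\subset A$ in which $B$ separates the factor states of $A$. The
two algebras are simple and nuclear, each has a unique trace, and both are
weakly dense subalgebras of the hyperfinite $\mathrm{II}_1$ factor. Thus
separability cannot be dropped even if one imposes Sakai's hypothesis and that
of Longo and Popa together. (The theorem is incompatible with the general
Stone--Weierstrass theorems announced in the preprints \cite{X1,X2}.) Theorem
\ref{ext} gives a tracial factor state with no factorial extension to a
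containing algebra of density $\aleph_1$. By the results of Longo and Popa,
this is the smallest possible density.

The first example begins with a separable inclusion $D\subset C$ and a
selfadjoint $h\in C$ at distance $1$ from $D$. The algebra $D$ is weakly dense
in $C$ in every factor representation which annihilates a certain Cantor set
of peak projections $q_x$. We enlarge both algebras so that the corner at each
$q_x$ contains a new copy of the inclusion. In that corner $h$ is a
$\frac12$-Lipschitz function of its own copy, with coefficients in the smaller
algebra. A factor representation sees at most one $q_x$, and on passing to
successive corners the distance from $h$ to the smaller algebra is halved each
time. The two states which keep $h$ away from $D$ are continuous averages over
$x$, and the enlargement does not affect them.

Several ingredients have a history. Replacing every point of a space by a new
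space is the idea behind Fedorchuk's resolutions \cite{Fed} and the
nonmetrizable examples of Bishop and de Leeuw \cite{BdL}. Our new elements are
sums over shells around a closed projection, and so are determined in every
representation which annihilates that projection. Tanaka \cite{Tan} used this
device in his recent counterexample to Naimark's problem. The bases in Section
\ref{prelim} are the mutually unbiased bases of \cite{WF}. The second example
is built along a chain of length $\omega_1$, as is the algebra of Akemann and
Weaver \cite{AW}, but it needs no prediction principle.

Section \ref{prelim} fixes notation and introduces the projections $q_x$.
Section \ref{sep} constructs the separable inclusion. In Section \ref{res} we
resolve the $q_x$ and prove the main theorem. Section \ref{extension}, which
can be read independently, treats the extension of factor states.

\section{Peak projections and preliminary results}\label{prelim}

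Representations are unital, and we usually omit their names from formulas. The
closed linear span of a set $S$ is written $[S]$. We will use the theorem that
a $C^*$-algebra is nuclear if and only if its second dual is injective, in
which case each of its representations generates an injective von Neumann
algebra. Nuclearity passes to quotients, inductive limits and tensor products.
A von Neumann algebra is injective if it has an injective corner with full
central support. For these facts see \cite{BO}.

Suppose that $t$ is a selfadjoint contraction commuting with a unital
$C^*$-algebra $\Z$. We write $g\mapsto g(t)$ for the $*$-homomorphism on
$C([-1,1],\Z)$ which is the identity on $\Z$ and is the usual functional
calculus on scalar functions.

\begin{lemma}\label{basic}
Let $B\subset A$ be a unital inclusion such that $\pi(B)''=\pi(A)''$ whenever
$\pi$ is a direct sum of factor representations of $A$. Then $B$ separates the
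factor states of $A$. If $B$ is simple, then so is $A$.
\end{lemma}

\begin{proof}
Two factor states are vector states of the sum of their GNS representations,
which gives the first statement. Suppose that $B$ is simple and that $I$ is a
nonzero proper closed ideal of $A$. Take a pure state $\varphi$ of $A$ which
does not vanish on $I$. Its restriction to $B$ is pure. Since $B$ embeds in
$A/I$, this restriction also extends to a pure state of $A$ vanishing on $I$,
contrary to the first statement.
\end{proof}

We next define finite sets $\W_n$ of \emph{words of length $n$}. Put
$\W_0=\{+,-\}$. Given $\W_{n-1}$, choose a prime $d_n\ge5$ and an injection
$c:\W_{n-1}\to\mathbb Z/d_n$. Set $\W_n=\W_{n-1}\times\mathbb Z/d_n$ and
$K_n=\ell^2(\mathbb Z/d_n)$. For $vj\in\W_n$ define a unit vector in $K_n$ by
$$\xi_{vj}(s)=d_n^{-1/2}\exp\big(2\pi i\,(c(v)s^2+js)/d_n\big),$$
and let $e_{vj}$ be the projection onto it. For fixed $v$ these vectors form
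an orthonormal basis. For $v\ne v'$, the formula for the modulus of a
quadratic Gauss sum gives
\begin{equation}\label{gauss}
|\langle\xi_{vj},\xi_{v'j'}\rangle|=d_n^{-1/2}<\tfrac12 .
\end{equation}

Let $X=\varprojlim\W_n$ be the set of infinite words. We write $|z|$ for the
length of $z$ and $z|m$ for its initial segment in $\W_m$, and we call $z|0$
the \emph{sign} of $z$. The notation $v\preceq z$ means that $v$ is an initial
segment of $z$. For $z\in\W_n$ and $m\le n$, define projections in
$\bigotimes_k\Bo(K_k)$ by
$$e_{m,z}=e_{z|m+1}\otimes\cdots\otimes e_{z|n},\qquad p_z=e_{0,z},$$
an empty product being $1$. If $v\in\W_m$, then the projections $e_{m,z}$ with
$v\preceq z\in\W_n$ are mutually orthogonal and have sum $1$. By
\eqref{gauss}, for $z,z'\in\W_n$,
\begin{equation}\label{overlap}
\|e_{m,z}\,e_{m,z'}\|\le2^{m-n}\qquad\text{if }z|m\ne z'|m .
\end{equation}
Finally, for $x\in X$ let
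$$q_x=\bigwedge_np_{x|n},$$
the meet being taken in the second dual. This is the peak projection, in the
sense of \cite{Hay}, associated with $\sum_{n\ge1}2^{-n}p_{x|n}$. A
representation will be called \emph{diffuse} if it annihilates every $q_x$. In
a diffuse representation $e_{m,x|n}\to0$ strongly as $n\to\infty$, for all $m$
and $x$, because the limit is a finite sum of projections equivalent to $q_x$.

\section{A separable inclusion}\label{sep}

Let $L_n$ be the star with one leg $\{(w,t):0\le t\le1\}$ for each
$w\in\W_n$, the points $(w,0)$ being identified to a center $0$. We give it
the path metric. Let $\ell_w:L_n\to[0,1]$ be equal to $t$ at $(w,t)$ and to
$0$ on the other legs. We identify $L_0$ with $[-1,1]$ and write
$h=\ell_+-\ell_-$ for its coordinate function.

We will construct finite dimensional Hilbert spaces $H_n$, with
$H_0=\mathbb C$, and embeddings between the algebras
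$$C_n=C(L_n,\Bo(H_n))$$
which preserve the subalgebras $D_n=\Bo(H_n)$ of constant functions. Each
embedding is a composite of elementary ones. Given a unital injective
$*$-homomorphism $\varphi:C(L)\to C(L',\Bo(V))$, to \emph{adjoin $V$ by
$\varphi$} means to embed $C(L,\Bo(H))$ in $C(L',\Bo(H\otimes V))$ by
$\mathrm{id}\otimes\varphi$. We call $\varphi$ \emph{short} if these
embeddings, for all finite dimensional $H$, do not increase Lipschitz
constants.

To pass from $C_{n-1}$ to $C_n$, first adjoin $K_n$ by the short map
\begin{equation}\label{position}
\varphi(f)(vj,t)=f(v,t)\,e_{vj}+f(0)(1-e_{vj}),\qquad f\in C(L_{n-1}).
\end{equation}
Then, for each $w\in\W_n$ in some fixed order, adjoin a space $W_w$, called a
\emph{register}, by a map $\varphi_w:C(L_n)\to C(L_n,\Bo(W_w))$. These maps
are defined recursively in \eqref{register} below. Each register will have a
distinguished orthonormal basis, containing a vector $\Omega_w$, such that:
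\begin{enumerate}
\item[(R1)] $\varphi_w$ is short, and every $\varphi_w(f)(l)$ is diagonal;
\item[(R2)] $\varphi_w(f)(l)\,\Omega_w=f(l)\,\Omega_w$;
\item[(R3)] on $\Omega_w^\perp$, the operator $\varphi_w(f)(l)$ depends only
on $\ell_w(l)$ and on the restriction of $f$ to the leg $w$.
\end{enumerate}

For $v\in\W_m$, let $I_v$ be the ideal of $C_m$ consisting of the functions
which vanish wherever $\ell_v$ does. Let $t_v\in I_v$ be the function $\ell_v$
itself, regarded as an element of $C_m$. Thus $C_m$ is generated by $D_m$ and
the $t_v$, and $h=t_+-t_-$. The next two lemmas apply as far as the
construction has been carried out subject to (R1)--(R3).

\begin{lemma}\label{support}
Let $v\in\W_m$. Consider $C_m$, or any later algebra in the chain of
elementary embeddings, with underlying star $L_n$. In this algebra the
following hold.
\begin{enumerate}
\item Each $a\in I_v$ has the form $a(0)+\sum_{v\preceq z\in\W_n}a_z$, where
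$a_z$ vanishes wherever $\ell_z$ does, and $a_z=e_{m,z}a_ze_{m,z}$.
\item The values of $t_v$ lie in the tensor product of the commutative algebra
$\mathrm{span}\{e_{m,z}:v\preceq z\in\W_n\}$ with the diagonal algebras of the
registers.
\item If each register $W_w$ is restricted to $\Omega_w$, then $t_v(z,t)$
becomes $t\,e_{m,z}$ when $v\preceq z$, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements are clear in $C_m$, and we follow them through the elementary
embeddings. These send constants to constants. The map \eqref{position} sends
$a_z$ to the sum over $j$ of the functions $a_z\otimes e_{zj}$, placed on the
legs $zj$. This preserves all three statements. By (R2) and (R3), a register
map sends $a_z$ to a function which is constant off the leg $z$. As it acts
identically on the earlier tensor factors, it preserves (1). It preserves (2)
by (R1), and (3) by (R2).
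\end{proof}

Write $K_{\le n}=K_1\otimes\cdots\otimes K_n$, and let a bar denote the
conjugate space or operator. Define a unital $*$-homomorphism
$\sigma_n:C_n\to C([-1,1],\Bo(H_n\otimes\overline{K_{\le n}}))$ by
$$\sigma_n(a)(\pm t)=\sum_{z\in\W_n,\ z|0=\pm}a(z,t)\otimes\overline{p_z},
\qquad 0\le t\le1 .$$
Both signs give $a(0)\otimes1$ at $t=0$, and $\sigma_n(b)$ is the constant
$b\otimes1$ when $b\in D_n$. Let $\theta_n$ be the normalization of
$\sum_i\eta_i\otimes\overline{\eta_i}$, where $(\eta_i)$ is an orthonormal
basis of $K_{\le n}$. This vector does not depend on the basis. Let
$\Omega_n\in H_n\otimes\overline{K_{\le n}}$ be the tensor product of
$\theta_n$ with the vectors $\Omega_w$, $1\le|w|\le n$.

\begin{lemma}\label{commute}
The operators $S(\mu)=\sigma_n(h)(\mu)$, $-1\le\mu\le1$, commute with each
other, and $S(\mu)\Omega_n=\mu\Omega_n$.
\end{lemma}

\begin{proof}
By Lemma \ref{support}(2), we may restrict each register in $H_n$ to one of
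its basis vectors. Suppose first that these are all the $\Omega_w$. By Lemma
\ref{support}(3),
$$S(\pm t)=\pm tP_\pm,\qquad\text{where}\quad
P_\pm=\sum_{z|0=\pm}p_z\otimes\overline{p_z}.$$
The projections $P_\pm$ fix $\theta_n$. If $z$ and $z'$ have opposite signs,
then $\mathrm{Tr}(p_zp_{z'})=1/\dim K_{\le n}$ by \eqref{gauss}. It follows
that $P_+P_-$ is the projection onto $\theta_n$, so $P_+$ and $P_-$ commute.

Otherwise, let $W_w$ be the first register whose chosen vector is not
$\Omega_w$. By symmetry assume that $w$ has sign $+$. Just before $W_w$ is
adjoined, the restricted function $t_-$ vanishes on the leg $w$, by Lemma
\ref{support}(3). By (R3) it is identically zero afterwards, so $h$ restricts
to $t_+$. By Lemma \ref{support}, $t_+$ is constant on the legs of sign $-$,
and its restricted values lie in $\Z=\mathrm{span}\{p_z:z|0=+\}$. Hence every
$S(\mu)$ restricts to an element of the commutative algebra
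$\Z\otimes\overline\Z$.
\end{proof}

We can now define the registers for $w\in\W_{n+1}$. Let $W_w$ be a copy of
$H_n\otimes\overline{K_{\le n}}$, let $\Omega_w=\Omega_n$, and let $P$ be the
projection onto $\Omega_w$. Extend $\Omega_w$ to an orthonormal basis which
diagonalizes all the $S(\mu)$. Put
$$\sigma_w(a)(l)=\sigma_n(a)(2\ell_w(l)-1),\qquad a\in C_n,\ l\in L_{n+1}.$$
For $f\in C(L_{n+1})$ define $f^w\in C_0$ by $f^w(\mu)=f(w,\frac{1+\mu}2)$,
and set
\begin{equation}\label{register}
\varphi_w(f)(l)=f(l)P+\sigma_w(f^w)(l)\,(1-P).
\end{equation}
This is a unital injective $*$-homomorphism with diagonal values, and it
satisfies (R2) and (R3). Shortness can be checked on each leg separately. Off
the leg $w$ the second term is constant. On the leg $w$ we have
$\varphi_w(f)=\sigma_w(f^w)$ by Lemma \ref{commute}. Here the passage from $f$
to $f^w$ halves the Lipschitz constant, the inclusion $C_0\subset C_n$ and the
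map $\sigma_n$ do not increase it, and the final change of variable doubles
it. The same holds for matrix valued $f$. Thus (R1) holds, and the recursion
is complete. Lemma \ref{commute} also gives
\begin{equation}\label{copy}
\varphi_w(2\ell_w-1)=\sigma_w(h).
\end{equation}

Let $C$ and $D$ be the inductive limits of the $C_n$ and the $D_n$. Then $C$
is nuclear and $D$ is a UHF algebra. Let $V_w$ be the tensor product of the
registers adjoined before $W_w$. For $|w|=n\ge1$ we regard $\sigma_w$ as a
unital $*$-homomorphism $C_{n-1}\to C_n$. It maps $D_{n-1}$ into $D_n$, and
its range commutes with $\Bo(K_{\le n}\otimes V_w)$.

\begin{lemma}\label{half}
Let $v\preceq w$ with $|v|<|w|$. There is a $\frac12$-Lipschitz function
$g_{v,w}$ from $[-1,1]$ to the diagonal positive contractions on $V_w$ such
that
$$p_wt_v=t_vp_w=p_w\,g_{v,w}(\sigma_w(h)).$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{support} to $a=t_v$, in the algebra reached just before $W_w$
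is adjoined. Since $p_w=p_ve_{|v|,w}$, part (2) shows that $p_w$ commutes with
$t_v$, and that $p_wt_v(l)$ is the product of $p_w$ with a diagonal positive
contraction on $V_w$. We have $p_wa_z=0$ for $z\ne w$, so by part (1) this
contraction depends only on $\ell_w(l)$. Write it as
$g_{v,w}(2\ell_w(l)-1)$. All the embeddings are short, so $t_v$ is
$1$-Lipschitz and $g_{v,w}$ is $\frac12$-Lipschitz. Now use \eqref{copy}.
\end{proof}

Let $s_N:C_N\to D_N$ be evaluation at the center of the star. The following
lemma is where factoriality is used.

\begin{lemma}\label{diffuse}
In a diffuse factor representation of $C$, we have $s_N(a)\to a$ strongly for
every $a\in\bigcup_mC_m$.
\end{lemma}

\begin{proof}
We may assume that $a\in I_v$ with $v\in\W_m$, and that $\|a\|\le\frac12$. Fix
a vector $\zeta$ and an integer $n>m$. For $w\in\W_n$ and $N\ge n$, let
$c_N(w)$ be the support projection, in the given representation, of the ideal
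$\sum_{w\preceq z\in\W_N}I_z$ of $C_N$. For fixed $N$ these are mutually
orthogonal central projections of $C_N''$. By Lemma \ref{support}(1), the
contraction $a-s_N(a)$ is supported by the projection
$\sum_{v\preceq w\in\W_n}c_N(w)e_{m,w}$. Hence
$$\|(a-s_N(a))\zeta\|^2\le
\sum_{v\preceq w\in\W_n}\langle c_N(w)e_{m,w}\zeta,\zeta\rangle .$$
Along any free ultrafilter on the integers $N$, the $c_N(w)$ converge weakly
to central elements of $C''$. These are nonnegative scalars with sum at most
$1$. Therefore
$$\limsup_N\|(a-s_N(a))\zeta\|^2\le\max_{v\preceq w\in\W_n}\|e_{m,w}\zeta\|^2.$$
The projections $e_{m,w}$ decrease as $w$ is extended. If the right side did
not tend to $0$ as $n\to\infty$, K\"onig's lemma would give an $x\in X$ with
$\inf_n\|e_{m,x|n}\zeta\|>0$. This is impossible in a diffuse representation.
\end{proof}

\section{A proper subalgebra which separates the factor states}\label{res}

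We work in the algebra $\prod_{n\ge0}C_n$ of bounded sequences. Let $\K$ be
its ideal of null sequences. Modulo $\K$, we identify an element of $C$ with
any sequence converging to it.

Let $E_m\subset\prod_{|w|\ge1}\Bo(V_w)$ consist of the bounded families
$(y_w)$ such that each $y_w$ is diagonal in every register $W_u$ with $|u|>m$.
It is the direct sum of a finite dimensional algebra and a matrix algebra over
a commutative algebra. So the closure $E$ of $\bigcup_mE_m$ is nuclear. Note
that $E_0$ is commutative.

For $x\in X$ and $N\ge1$ put
$$T_N(x)=\{x|N\}\cup\bigcup_{n=1}^N\{w\in\W_n:\ x|(n-1)\preceq w\ne x|n\}.$$
The projections $p_w$, $w\in T_N(x)$, are mutually orthogonal with sum $1$.
For $a=(a_n)\in\prod C_n$ and $y\in E$, define sequences $\Lambda_x(a)$ and
$\Theta_x(y)$, with zeroth term $0$, by
$$\Lambda_x(a)_N=\sum_{w\in T_N(x)}p_w\,\sigma_w(a_{|w|-1}),\qquad
\Theta_x(y)_N=\sum_{w\in T_N(x)}p_w\,y_w .$$
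Then $\Lambda_x$ and $\Theta_x$ are $*$-homomorphisms with commuting ranges,
and they are unital modulo $\K$. If $b$ lies in either range, then modulo $\K$
it commutes with each $p_{x|n}$, and
\begin{equation}\label{shell}
b\,(1-p_{x|n})=b_n(1-p_{x|n})\in C_n .
\end{equation}

Let $A_0$ and $B_0$ be the algebras of convergent sequences in $\prod C_n$ and
$\prod D_n$ respectively, and put
\begin{align*}
A_{k+1}&=C^*\big(A_0,\ \Theta_x(E),\ \Lambda_x(A_k):x\in X\big),\\
B_{k+1}&=C^*\big(B_0,\ \Theta_x(E),\ \Lambda_x(B_k):x\in X\big).
\end{align*}
These sequences of algebras are increasing. Let $\tA$ and $\tB$ be the
closures of their unions. Each is invariant under every $\Lambda_x$, and
$\tB\subset\prod D_n$.

Call a representation $\pi$ of $\tA$ on $H$ \emph{regular} if it vanishes on
$\K$. Then $C$ acts on $H$, and $q_x$ commutes with $\Lambda_x(\tA)$ and
$\Theta_x(E)$. We define
$$\pi_x(a)=\pi(\Lambda_x(a))\big|_{q_xH},\qquad H_x=[Dq_xH].$$
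The representation $\pi_x$ of $\tA$ is again regular, since $\Lambda_x(a)$ is
orthogonal to some $p_{x|n}$ modulo $\K$ when $a$ has finitely many nonzero
terms. Operators on $q_xH$ will be extended by zero on its complement.

By \eqref{shell}, in a diffuse regular representation each generator of $\tA$
is the strong* limit of its terms. The same is then true of every element of
$\tA$. In particular $\tA''=C''$ and $\tB''=D''$ in such a representation.

\begin{lemma}\label{corner}
Let $\pi$ be a regular representation. The spaces $H_x$ are mutually
orthogonal and $\tA$-invariant, their projections lie in $D''$, and $\pi$ is
diffuse on the complement of their sum. On $H_x$, with $q=q_x$, the following
hold.
\begin{enumerate}
\item If $v\not\preceq x$, then $I_v\subset D''$.
\item If $v\preceq x$, then $t_v$ commutes with $q$, and $t_v(p_v-q)\in D''$.
Moreover $t_vq=G_v(\pi_x(h))$, where $G_v$ is a $\frac12$-Lipschitz function
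from $[-1,1]$ to the positive contractions in $\Theta_x(E_0)q$.
\item $C$ lies in the von Neumann algebra generated by $D$, $\Theta_x(E)q$ and
$\pi_x(h)$.
\item The corner $qA_{k+1}''q$ is generated by the commuting algebras
$\Theta_x(E)q$ and $\pi_x(A_k)$. The same holds with $(B_{k+1},B_k)$ or
$(\tA,\tA)$ in place of $(A_{k+1},A_k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection onto $H_x$ is the central support of $q$ in $D''$. The vectors
$\zeta\in D_nqH$, for $n$ as large as we please, span a dense subspace of
$H_x$, and they satisfy $\zeta=e_{n,x|N}\zeta$ for all $N\ge n$. So
\eqref{overlap} shows that $q_{x'}H_x=0$ for $x'\ne x$. This gives the
orthogonality.

Let $a\in I_v$ with $v\not\preceq x$, and let $n\ge|v|$. The summands $a_z$ in
Lemma \ref{support}(1) live on different legs, so \eqref{overlap} gives
$$\|(a-s_N(a))\,e_{n,x|N}\|\le2\|a\|\,2^{n-N}.$$
Thus $s_N(a)\to a$ strongly on $H_x$. Hence $a$ leaves $H_x$ invariant, and
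(1) holds.

Now let $v=x|m$. By Lemma \ref{half}, $t_v$ commutes with $p_{x|n}$ for $n>m$,
and so with $q$. Expand $t_v$ in $C_n$ as in Lemma \ref{support}(1). The
projection $p_v-p_{x|n}$ annihilates the summand indexed by $x|n$, and (1)
applies to the other summands. So $t_v(p_v-p_{x|n})$ acts on $H_x$ as an
element of $D''$, and hence so does its strong limit $t_v(p_v-q)$. Next, let
$g_v(\mu)\in E_0$ have entry $g_{v,w}(\mu)$ when $w$ properly extends $v$, and
$0$ otherwise. Summing Lemma \ref{half} over the words in $T_N(x)$ which extend
$v$, for $N>m$, we get
$$t_vp_v=(\Theta_x\circ g_v)(\Lambda_x(h))\quad\text{modulo }\K .$$
Multiplication by $q$ completes the proof of (2).

Since $t_v$ commutes with $D_m$, it is a finite sum of terms $ut_vp_vu^*$ with
$u\in D_m$. So (1) and (2) show that $H_x$ is $C$-invariant and that (3)
holds.

Let $M$ be the von Neumann algebra on $qH$ generated by $\Theta_x(E)q$ and
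$\pi_x(A_k)$, and let $R$ be the von Neumann algebra on $H_x$ generated by $D$
and $M$. If $b\in D_m$, then $qbq=b'q$ for an operator $b'$ on the registers
$W_u$ with $|u|\le m$. Hence $qDq\subset\Theta_x(E)q$, and so $qRq=M$. By (3),
$R$ contains $C$. Suppose that $b$ belongs to $\Theta_{x'}(E)$ or to
$\Lambda_{x'}(A_k)$. Then $b(1-q_{x'})$ is a strong limit of elements of $C$,
by \eqref{shell}. On $H_x$, the operator $bq_{x'}$ is zero if $x'\ne x$, and
belongs to $M$ if $x'=x$. Thus $H_x$ is $A_{k+1}$-invariant and $A_{k+1}''=R$
there. The other two cases of (4) are proved in the same way. For $B_{k+1}$,
the elements in \eqref{shell} lie in $D$, and (3) is not needed.
\end{proof}

Call $\pi$ \emph{admissible} if it is a direct sum of regular factor
representations of $\tA$. We make two observations about such a
representation. First, each $\pi_x$ is admissible. Indeed, a nonzero corner of
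a factor is a factor, and two commuting von Neumann algebras which generate a
factor are factors, so this follows from Lemma \ref{corner}(4). Second, the
complement of $\bigoplus_xH_x$ is a direct sum of diffuse factor
representations of $C$. By Lemma \ref{diffuse} we have $\tA''=D''$ on this
complement.

\begin{proposition}\label{contract}
If $\pi$ is admissible, then $\pi(h)\in\pi(\tB)''$.
\end{proposition}

\begin{proof}
We prove the following by induction on $k$. If $\pi$ is admissible, $\Z$ is an
abelian von Neumann algebra commuting with $\pi(\tA)$, and $g:[-1,1]\to\Z$ is
Lipschitz, then
\begin{equation}\label{estimate}
\dist\big(g(h),\,(\tB\cup\Z)''\big)\le2^{-k}\Lip(g).
\end{equation}
The proposition follows by taking $\Z=\mathbb C$ and $g(\mu)=\mu$.

For $k=0$, compare $g(h)$ with $g(0)$. Assume the statement for $k$, and write
$R=(\tB\cup\Z)''$. The projections onto the $H_x$ are central in $R$ and
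commute with $g(h)$. On the complement of their sum $g(h)$ belongs to $R$. So
it suffices to work on a single $H_x$. We take $x$ to have sign $+$, the other
case being symmetric, and write $q=q_x$. Since $t_+t_-=0$,
$$g(h)=g(t_+)+g(-t_-)-g(0).$$
By Lemma \ref{corner}, the operators $t_-$ and $t_+(1-q)$ belong to $R$. Hence
$g(h)$ differs by an element of $R$ from
$$g(t_+)q=g_1(\pi_x(h)),\qquad\text{where}\quad g_1(\mu)=g(G_+(\mu)).$$
The function $g_1$ takes its values in the abelian von Neumann algebra $\Z_1$
on $qH$ generated by $\Z q$ and $\Theta_x(E_0)q$. This algebra commutes with
$\pi_x(\tA)$. Evaluating at its characters shows that
$\Lip(g_1)\le\frac12\Lip(g)$. Since $(\pi_x(\tB)\cup\Z_1)''\subset qRq$, the
induction hypothesis for $\pi_x$ and $g_1$ gives \eqref{estimate} for $k+1$.
\end{proof}

\begin{proposition}\label{dense}
If $\pi$ is admissible, then $\pi(\tA)''=\pi(\tB)''$.
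\end{proposition}

\begin{proof}
We show that $\pi(A_k)\subset\pi(\tB)''$ by induction on $k$, for all
admissible $\pi$ at once. Note that $\pi_x(\tB)''\subset\pi(\tB)''$. For $k=0$
the inclusion is known on the diffuse part. On $H_x$ it follows from Lemma
\ref{corner}(3), and from Proposition \ref{contract} applied to $\pi_x$. For
the inductive step, let $a\in A_k$ and write
$$\pi(\Lambda_x(a))=\pi(\Lambda_x(a))(1-q_x)+\pi_x(a).$$
The first term is a strong limit of elements of $\pi(A_0)$, by \eqref{shell}.
The second lies in $\pi_x(\tB)''$ by the induction hypothesis.
\end{proof}

It remains to pass to a simple quotient and to check that the inclusion stays
proper.

\begin{theorem}\label{main}
There is a unital inclusion $B\subsetneq A$ of simple nuclear $C^*$-algebras
such that $\pi(B)''=\pi(A)''$ for every direct sum $\pi$ of factor
representations of $A$. In particular, $B$ separates the factor states of $A$.
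Each algebra has a unique tracial state, and in the tracial representation of
$A$ both generate the hyperfinite $\mathrm{II}_1$ factor.
\end{theorem}

\begin{proof}
We begin with an observation. Let $\omega$ be a state of $\tA$ which vanishes
on $\K$ and restricts to the trace on $\bigotimes_n\Bo(K_n)$. For $b\in D_m$,
$$\omega(b^*p_{x|n}b)\le\|b\|^2\,\omega(e_{m,x|n})\longrightarrow0 .$$
So the cyclic vector of $\omega$ is orthogonal to each of the invariant
subspaces $H_x$. Hence the GNS representation of $\omega$ is diffuse.

Let $A$ be the quotient of $\tA$ by the intersection of the kernels of all
diffuse regular representations, and let $B$ be the image of $\tB$.
Proposition \ref{dense} and Lemma \ref{basic} give the statements about factor
representations and factor states.

\emph{The inclusion is proper.} Fix a free ultrafilter $\mathcal U$, and
define states on $\tA$ by
$$\omega_\pm(a)=\lim_{n\to\mathcal U}
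\langle\sigma_n(a_n)(\pm1)\,\Omega_n,\Omega_n\rangle .$$
The observation applies to them, because $\theta_n$ is a trace vector for
$\Bo(K_{\le n})$. So they are states of $A$. They agree on $B$, since
$\sigma_n$ maps $D_n$ to constant functions. But $\omega_\pm(h)=\pm1$ by Lemma
\ref{commute}.

\emph{Nuclearity.} Let $\pi$ be the universal representation of $\tA/\K$. The
algebra $\pi(B_0)=D$ is nuclear. Assume that $\pi(B_k)$ is nuclear. Then so is
its quotient $\pi_x(B_k)$. By Lemma \ref{corner}(4), the corner
$q_x\pi(B_{k+1})''q_x$ is generated by two commuting nuclear algebras, and so
is injective. Hence $\pi(B_{k+1})''$ is injective on each $H_x$, and on the
complement of their sum it equals $D''$. Thus $\pi(B_{k+1})''$, which is the
second dual of $\pi(B_{k+1})$, is injective. By induction every $\pi(B_k)$ is
nuclear, and therefore $B$ is nuclear. The same argument, starting from $C$,
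applies to $A$.

\emph{Simplicity.} We work modulo $\K$. Let $D^\circ=\bigcup_nD_n$, and let
$B^\circ$ be the dense $*$-subalgebra of $\tB$ generated by $D^\circ$ and the
algebras $\Lambda_x(\tB)$ and $\Theta_x(E)$. Fix a unit vector $\zeta$ in a
diffuse regular representation $\rho$. We claim that for $b\in B^\circ$,
$c\in D^\circ$ and $\epsilon>0$, there is a contraction $y\in D^\circ$ with
$$bcy\in D^\circ,\qquad\|y\zeta-\zeta\|<\epsilon .$$
Suppose that $b$ is a generator associated with $x$, and that $c\in D_m$. Take
$y=1-e_{m,x|n}$ for large $n$. Then $p_{x|n}cy=0$, and \eqref{shell} applies.
Now suppose that the claim holds for $b$ and $b'$, and choose $y$ for the pair
$(b',c)$. If $y'$ is chosen for $(b,cy)$, then $yy'$ works for $b+b'$. If $y'$
is chosen for $(b,b'cy)$, then $yy'$ works for $bb'$. This proves the claim.

Take $c=1$, and let $\pi$ be any nonzero representation of $B$. Both $\pi$ and
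$\rho$ are isometric on the simple algebra $D$, so
$$\|\pi(b)\|\ge\|\pi(by)\|=\|\rho(by)\|\ge\|\rho(b)\zeta\|-\epsilon\|b\| .$$
As $\epsilon$, $\zeta$ and $\rho$ are arbitrary, $\pi$ is isometric. Thus $B$
is simple, and $A$ is simple by Lemma \ref{basic}.

\emph{Traces.} The formula $\tau(a)=\lim_{\mathcal U}\mathrm{tr}(s_n(a_n))$
defines a tracial state of $\tA$, which passes to $A$ by the observation. Let
$\omega$ be any state of $A$ whose restriction to $B$ is tracial. Its GNS
representation is diffuse, so $\omega(b)=\lim_n\mathrm{tr}(b_n)$ for
$b\in\tB$. Hence $B$ has a unique tracial state. The extreme tracial states of
$A$ are factor states which agree on $B$, so there is only one of them, namely
$\tau$. Finally, $\pi_\tau(A)''=\pi_\tau(B)''=\pi_\tau(D)''$, and this is the
hyperfinite $\mathrm{II}_1$ factor.
\end{proof}

{\bf Remark} \ In the language of \cite{Hay}, every minimal projection $q$ of
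$A^{**}$ is a $p$-projection for $B$. Indeed, let $\varphi$ be the pure state
supported by $q$. Its restriction to $B$ is pure. This restriction has only
one pure extension, and hence only one state extension. So its support, a
closed projection of $B^{**}$, is equal to $q$. Now apply Propositions 5.4 and
5.8 of \cite{Hay}, which say that a closed projection is a $p$-projection for
its own $C^*$-algebra and remains one in any containing algebra. The inclusion
is therefore also a selfadjoint counterpart of Cole's example.

\section{A factor state with no factorial extension}\label{extension}

Define countable groups $\Gamma_\alpha$, $\alpha<\omega_1$, by taking
$\Gamma_0$ to be trivial,
$$G_\alpha=\Gamma_\alpha\times\langle z_\alpha\rangle,\qquad
\Gamma_{\alpha+1}=G_\alpha*\langle u_\alpha\rangle,$$
and forming unions at limit ordinals. Here $z_\alpha$ and $u_\alpha$ have
infinite order. Let $\Gamma$ be the union of all the $\Gamma_\alpha$. In a
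free product of two infinite groups, every nontrivial conjugacy class is
infinite. The same is therefore true in $\Gamma$, so the canonical trace of
$C^*_r(\Gamma)$ is a factor state. Let $N_\alpha$ be the subgroup generated by
$\Gamma_\alpha$ and the $z_\gamma$ with $\gamma\ge\alpha$. Note that
$z_\alpha$ is central in $N_\alpha$.

We now define compact metrizable $\Gamma_\alpha$-spaces $Y_\alpha$, on which
$z_\alpha$ is understood to act trivially. For $\alpha<\beta$ there will be
continuous $G_\alpha$-equivariant maps
$$r_{\alpha\beta}:Y_\beta\to Y_\alpha,\qquad
j_{\beta\alpha}:Y_\alpha\to Y_\beta,\qquad
r_{\alpha\beta}\,j_{\beta\alpha}=\mathrm{id},$$
compatible with composition. We write $r$ and $j$ when the indices are clear.
Let $Y_0=[0,1]$, choose distinct points $o_0^\gamma\in Y_0$ for
$\gamma<\omega_1$, and put $o_\alpha^\gamma=j_{\alpha0}(o_0^\gamma)$. At limit
ordinals, including $\omega_1$, we take inverse limits along the maps $r$. We
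set $Y=Y_{\omega_1}$.

For the successor step write $G=G_\alpha$ and $o=o_\alpha^\alpha$. If
$\eta\in\Gamma_{\alpha+1}\setminus G$, let $\iota(\eta)\in G$ be the factor,
possibly trivial, which precedes the first power of $u_\alpha$ in the reduced
form of $\eta$. Let $\Gamma_{\alpha+1}$ act on the compact space of all
functions $F:\Gamma_{\alpha+1}\to Y_\alpha$ by
$(\theta F)(\eta)=F(\eta\theta)$. For $y\in Y_\alpha$ define
$$j(y)(\eta)=\begin{cases}\eta y,&\eta\in G,\\
\iota(\eta)o,&\eta\notin G.\end{cases}$$
Let $Y_{\alpha+1}$ be the closure of $\Gamma_{\alpha+1}\,j(Y_\alpha)$, and let
$r(F)=F(1)$. Every $F\in Y_{\alpha+1}$ satisfies $F(g\eta)=gF(\eta)$ for
$g\in G$, and both $j$ and $r$ are $G$-equivariant.

\begin{lemma}\label{step}
In the successor step, $r(\eta j(y))\in\Gamma_\alpha o$ whenever
$\eta\notin G$. If $F\in Y_{\alpha+1}$ and $r(F)\notin\Gamma_\alpha o$, then
$F=j(r(F))$.
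\end{lemma}

\begin{proof}
The first statement is immediate from the definition of $j$. For the second,
it is enough to show that for all $F\in Y_{\alpha+1}$ and $\eta\notin G$,
$$F(\eta)=\iota(\eta)o\qquad\text{or}\qquad F(1)=\iota(\eta^{-1})o .$$
This is a closed condition, so we may take $F=\theta j(y)$. If
$\theta\notin G$ and $\iota(\theta)=\iota(\eta^{-1})$, the second alternative
holds. Otherwise no powers of $u_\alpha$ cancel in the product $\eta\theta$.
Then $\eta\theta\notin G$ and $\iota(\eta\theta)=\iota(\eta)$, so the first
alternative holds.
\end{proof}

For $\alpha\le\beta<\omega_1$, let $U_{\alpha\beta}$ be the complement in
$Y_\alpha$ of the countable set
$\bigcup_{\alpha\le\gamma<\beta}\Gamma_\alpha o_\alpha^\gamma$.

\begin{lemma}\label{lift}
Let $y\in U_{\alpha\beta}$. Then $j_{\beta\alpha}(y)$ is the only point of
$Y_\beta$ lying over $y$. If $\eta\in\Gamma_\beta$ maps this point into
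$j_{\beta\alpha}(Y_\alpha)$, then $\eta\in N_\alpha$.
\end{lemma}

\begin{proof}
We use induction on $\beta$. The case $\beta=\alpha$ is trivial, and limit
stages follow by projecting to earlier ones. Assume the lemma for $\beta$, let
$y\in U_{\alpha,\beta+1}$, and put $y'=j_{\beta\alpha}(y)$.

We claim that $y'\notin\Gamma_\beta o_\beta^\beta$. Suppose that
$\eta y'=o_\beta^\beta=j_{\beta\alpha}(o_\alpha^\beta)$ with
$\eta\in\Gamma_\beta$. Then $\eta\in N_\alpha$ by hypothesis. The elements
$z_\gamma$ with $\alpha\le\gamma<\beta$ fix $j_{\beta\alpha}(Y_\alpha)$
pointwise. Hence $y\in\Gamma_\alpha o_\alpha^\beta$, which was excluded.

By Lemma \ref{step}, $j(y')$ is the only point of $Y_{\beta+1}$ over $y'$.
Suppose that $\eta j(y')=j(y'')$, where $\eta\in\Gamma_{\beta+1}$ and
$y''\in j_{\beta\alpha}(Y_\alpha)$. Then $y'=r(\eta^{-1}j(y''))$, so the claim
and Lemma \ref{step} force $\eta\in G_\beta$. Write $\eta=\eta_0z_\beta^k$ with
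$\eta_0\in\Gamma_\beta$. Then $\eta_0y'=y''$, so $\eta_0$, and with it $\eta$,
belongs to $N_\alpha$.
\end{proof}

\begin{theorem}\label{ext}
The canonical trace of $C^*_r(\Gamma)$ is a factor state which has no
extension to a factor state of $C(Y)\rtimes_r\Gamma$. The latter algebra has
density $\aleph_1$.
\end{theorem}

\begin{proof}
The algebra $C(Y)$ is the union of the separable algebras $C(Y_\beta)$,
$\beta<\omega_1$, and $\Gamma$ has cardinality $\aleph_1$. This gives the last
statement. Let $\omega$ be any state extending the trace. Let $M$ be the von
Neumann algebra generated by its GNS representation, $\xi$ the cyclic vector,
and $\mu_\alpha$ the probability measure which $\omega$ induces on $Y_\alpha$.

We first find an $\alpha$ such that $\mu_\alpha$ has no atom in the set
$R_\alpha=\bigcup_{\gamma\ge\alpha}\Gamma_\alpha o_\alpha^\gamma$. If there is
no such $\alpha$, choose for each countable limit ordinal $\alpha$ an atom
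$g_\alpha o_\alpha^{\gamma(\alpha)}$ with $\gamma(\alpha)\ge\alpha$. Each
$g_\alpha$ lies in $\Gamma_\beta$ for some $\beta<\alpha$. By the pressing
down lemma, a single $\beta$ serves for uncountably many $\alpha$. As
$\Gamma_\beta$ is countable, we may assume that $g_\alpha=g$ for all of these.
Then $\mu_\beta$ has an atom at each of the uncountably many distinct points
$g\,o_\beta^{\gamma(\alpha)}$, which is absurd.

Fix such an $\alpha$, and let $Z=[C(Y_\alpha)N_\alpha\xi]$. The set $R_\alpha$
is $\Gamma_\alpha$-invariant, and the $z_\gamma$ with $\gamma\ge\alpha$ commute
with $C(Y_\alpha)$. So $Z$ is $N_\alpha$-invariant, and the spectral measure
on $Y_\alpha$ of any vector in $Z$ has no atom in $R_\alpha$. By Lemma
\ref{lift}, for $\alpha\le\beta<\omega_1$ the spectral measure of such a
vector on $Y_\beta$ is carried by $j(U_{\alpha\beta})$. Consequently
$f\in C(Y_\beta)$ acts on $Z$ as $f\circ j\in C(Y_\alpha)$ does. In particular
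$Z$ is $C(Y)$-invariant, and its translates $\eta Z$, $\eta\in\Gamma$, span
the whole space.

Let $q\in M$ be the meet over $\beta$ of the spectral projections of the
closed sets $j_{\beta\alpha}(Y_\alpha)$. Then $q$ is the identity on $Z$. If
$\eta\notin N_\alpha$, then $q\eta Z=0$ by the second part of Lemma
\ref{lift}. Hence $q$ is the projection onto $Z$, and $qMq$ is generated by
the restrictions to $Z$ of $C(Y_\alpha)$ and $N_\alpha$. It follows that
$z_\alpha q$ is a central unitary of $qMq$. It is not a scalar, since
$\xi\in Z$ and $\langle z_\alpha\xi,\xi\rangle=0$. Thus $qMq$ is not a factor,
and neither is $M$.
\end{proof}

The algebra in Theorem \ref{main} has the cardinality of the continuum, and
its construction resolves all of the continuum many projections $q_x$. We do
not know whether the factorial Stone--Weierstrass conjecture, like the
extension conjecture, has a counterexample of density $\aleph_1$ in ZFC.

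\begin{thebibliography}{99}

\bibitem{Ak} C.A. Akemann, The general Stone--Weierstrass problem,
\emph{J. Funct. Anal.} {\bf 4} (1969), 277--294.

\bibitem{AW} C.A. Akemann and N. Weaver, Consistency of a counterexample to
Naimark's problem, \emph{Proc. Natl. Acad. Sci. USA} {\bf 101} (2004),
7522--7525.

\bibitem{AnB} J. Anderson and J.W. Bunce, Stone--Weierstrass theorems for
separable $C^*$-algebras, \emph{J. Operator Theory} {\bf 6} (1981), 363--374.

\bibitem{ArB} R.J. Archbold and C.J.K. Batty, Extensions of factorial states
of $C^*$-algebras, \emph{J. Funct. Anal.} {\bf 63} (1985), 86--100.

\bibitem{BdL} E. Bishop and K. de Leeuw, The representations of linear
functionals by measures on sets of extreme points, \emph{Ann. Inst. Fourier}
{\bf 9} (1959), 305--331.

\bibitem{BO} N.P. Brown and N. Ozawa, \emph{$C^*$-Algebras and
Finite-Dimensional Approximations}, Amer. Math. Soc., 2008.

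\bibitem{Cole} B.J. Cole, \emph{One-point parts and the peak point
conjecture}, Ph.D. thesis, Yale University, 1968.

\bibitem{Fed} V.V. Fedorchuk, Bicompacta with noncoinciding dimensionalities,
\emph{Soviet Math. Dokl.} {\bf 9} (1968), 1148--1150.

\bibitem{Gl} J. Glimm, A Stone--Weierstrass theorem for $C^*$-algebras,
\emph{Ann. of Math.} {\bf 72} (1960), 216--244.

\bibitem{Hay} D.M. Hay, Closed projections and peak interpolation for operator
algebras, \emph{Integral Equations Operator Theory} {\bf 57} (2007), 491--512.
Numbering as in the preprint of December 2005.

\bibitem{Kap} I. Kaplansky, The structure of certain operator algebras,
\emph{Trans. Amer. Math. Soc.} {\bf 70} (1951), 219--255.

\bibitem{Lo} R. Longo, Solution of the factorial Stone--Weierstrass
conjecture. An application of the theory of standard split $W^*$-inclusions,
\emph{Invent. Math.} {\bf 76} (1984), 145--155.

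\bibitem{Po} S. Popa, Semiregular maximal abelian $*$-subalgebras and the
solution to the factor state Stone--Weierstrass problem, \emph{Invent. Math.}
{\bf 76} (1984), 157--161.

\bibitem{Read} C.J. Read, On the quest for positivity in operator algebras,
\emph{J. Math. Anal. Appl.} {\bf 381} (2011), 202--214.

\bibitem{Sak} S. Sakai, On the Stone--Weierstrass theorem of $C^*$-algebras,
\emph{T\^ohoku Math. J.} {\bf 22} (1970), 191--199.

\bibitem{Tan} R. Tanaka, A separably representable counterexample to Naimark's
problem in ZFC, arXiv:2609.26930 (2026).

\bibitem{WF} W.K. Wootters and B.D. Fields, Optimal state-determination by
mutually unbiased measurements, \emph{Ann. Physics} {\bf 191} (1989),
363--381.

\bibitem{X1} \emph{On the Stone--Weierstrass theorem}, preprint,
arXiv:1111.2980 (2011).

\bibitem{X2} \emph{A complete solution to the problem of decomposing a
representation into irreducible representations and its applications to the
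solutions of three great problems in $C^*$-algebras}, preprint,
arXiv:1212.6192 (2012).

\end{thebibliography}
\end{document}
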